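\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bba}{\mathbb{A}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\bbn}{\mathbb{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\Prob}{Prob}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Cofinal families and definability of the integers]
{Cofinal families of finite sets and the definability of the integers in fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12L05; Secondary 03C60, 11B30, 37A44}

\begin{document}

\begin{abstract}
Let $K$ be a field of characteristic zero, with arbitrary additional structure. Suppose that some definable family of finite subsets of $K$ is cofinal, so that every finite subset of $K$ lies in one of its members. We show that the family of all finite subsets of $K$ is then definable. Hence $\bbz$ is definable and the theory of $K$ is undecidable. The proof rests on a combinatorial theorem: given disjoint finite sets $S,T\subset K$ and any finite set $V$ that is large enough under inclusion, some M\"obius transformation sends $S$ into $V$ and $T$ into its complement. As an application, if every polynomial takes finitely many or cofinitely many values on the $K$-points of every affine curve, then $K$ is algebraically closed or defines $\bbz$.
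\end{abstract}

\maketitle

\section{Introduction}

Call a family of finite subsets of a field $K$ \emph{cofinal} if each finite subset of $K$ lies in one of its members. We study the following question, in which ``definable'' allows parameters.

\vspace{.4cm}
\noindent{\bf Question.} Let $K$ be a field of characteristic $0$ with any additional first-order structure. If some definable family of finite subsets of $K$ is cofinal, must $\bbz$ be definable in $K$?
\vspace{.4cm}

\noindent If one formula cuts out every finite set exactly, then $\bbz$ is definable by a classical device (see \cite{JR62}). A cofinal family, however, gives no control over the unwanted points of its members. The closest earlier results use further structure:
\begin{enumerate}
\item In a number field, $\bbz$ is definable \cite{JR59} and finite sets can be coded \cite{Rumely}, by means of the primes of the field.
\item In a ring of algebraic integers, J.~Robinson \cite{JR62} obtains undecidability from definable families of finite sets, by means of divisibility.
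\item In the real field, Hieronymi \cite{Hier} defines $\bbz$ from any closed discrete set with a somewhere dense definable image, by means of the order.
\end{enumerate}
None of these tools is available in a field such as $\overline{\bbq}$.

We have not found the Question in print in this generality. It is a strong form of the obstacle isolated by Krupi\'nski, Tanovi\'c and Wagner \cite{KTW} in their work on Podewski's conjecture. That conjecture says that an infinite field is algebraically closed if it is \emph{minimal}, meaning that all its definable subsets are finite or cofinite. They reduce it to fields carrying a definable well partial order with an infinite chain, and they exclude such orders when these are ``almost linear''. The conjecture was proved by Wagner \cite{Wagner} in positive characteristic and by Koenigsmann for large fields (see \cite{BSF}). Conant, Freitag, Terry and Ye \cite{CFTY} recently proved it for fields with finitely many extensions of each degree.

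We answer the Question affirmatively, with no hypothesis on the field or on the shape of the family (Theorem~\ref{main}). For example, $\overline{\bbq}$ becomes undecidable on adding \emph{any} ordering of type $\omega$. We then consider fields in which only the projections of algebraic curves are assumed to be finite or cofinite. In characteristic $0$, such a field is algebraically closed unless it defines $\bbz$ (Theorem~\ref{main2}). This applies to the decidable, the simple and the NIP fields with that property, and it contains the case of minimal fields.

The unwanted points are removed by a M\"obius transformation. Fix disjoint finite sets $S$ and $T$, and suppose that no map $x\mapsto a+\lambda/(x+c)$ sends $S$ into $V$ and $T$ into the complement of $V$. Two things follow.
\begin{enumerate}
\item By a polynomial ergodic theorem, the indicator function of $V$ is nearly constant on small scales. So if $V$ has positive density on a large box, it almost fills a slightly smaller one.
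\item If $V$ almost fills a box, we take $\lambda$ divisible by $\prod_{x\in S}(x+c)$, as in G\"odel's coding of finite sequences. The image of $S$ then usually lies in $V$, and so must the image of some $y\in T$. This gives $V$ positive density on a finer box, with the new denominator $y+c$.
\end{enumerate}
For suitable choices of $c$, the gain in (2) outweighs the loss in (1). The two steps can then be repeated forever, which is impossible for a finite set $V$.

The argument has two limits. It gives no explicit bound on how large $V$ must be. It also needs the members of the family to be finite, and for this reason we do not settle Wagner's problem on weakly small fields (see \cite{Milliet}).

\section{Sets that omit a M\"obius pattern}

In this section $k$ is a finitely generated field of characteristic $0$, and $S,T\subset k$ are disjoint non-empty finite sets. Put $m=\#S$. We say that $V\subset k$ {\bf separates} $(S,T)$ if there are $a,\lambda,c\in k$ with $-c\notin S\cup T$ and
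\[
a+\frac{\lambda}{x+c}\in V\quad(x\in S),\qquad
a+\frac{\lambda}{y+c}\notin V\quad(y\in T).
\]
Let $\CX$ be the set of all $V\subset k$ that do not separate $(S,T)$. It is a closed subset of the compact metrizable space $\{0,1\}^k$, and it is stable under $V\mapsto\alpha V+\beta$ for $\alpha\in k^\times$ and $\beta\in k$. Multiplying $S$ and $T$ by the same non-zero element does not change $\CX$.

Our one substantial input is the following theorem of Best and Ferr\'e Moragues. It is the analogue for fields of a theorem of Frantzikinakis and Kra for $\bbz$.

\begin{thm}[\cite{BM}]\label{ergodic}
Let $F$ be a countable field of characteristic $0$, let $(\tau_a)_{a\in F}$ be an ergodic measure-preserving action of $(F,+)$ on a probability space $(X,\mu)$, and let $(\Psi_j)$ be a F\o lner sequence in $(F,+)$. Suppose that $p_1,\ldots,p_l$ are polynomials in one variable over $F$ such that $1,p_1,\ldots,p_l$ are linearly independent over $F$. Then, for all $f_1,\ldots,f_l\in L^\infty(\mu)$,
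\[
\frac{1}{\#\Psi_j}\sum_{c\in\Psi_j}\ \prod_{i=1}^l f_i\circ\tau_{p_i(c)}
\longrightarrow\prod_{i=1}^l\int f_i\,d\mu\qquad\text{in }L^2(\mu).
\]
\end{thm}

It implies that the members of $\CX$ have uniformly small boundary.

\begin{prop}\label{boundary}
For every $\varepsilon>0$ there is a non-empty finite set $\Psi\subset k$ such that, for all $V\in\CX$ and all $z,w\in k$,
\[
\#\{\psi\in\Psi\mid z+\psi w\in V,\ z+\psi w+w\notin V\}\leq\varepsilon\,\#\Psi.
\]
\end{prop}

\begin{proof}
Let $k$ act on $\CX$ by $\tau_aV=V-a$. Consider the clopen sets
\[
A=\{V\in\CX\mid 0\in V\},\qquad E=\{V\in\CX\mid 0\in V,\ 1\notin V\}.
\]
We first show that $\mu(A)\in\{0,1\}$ for every ergodic invariant probability measure $\mu$ on $\CX$. For $x\in S\cup T$, put
\[
p_x(X)=X\prod_{x'\in(S\cup T)\setminus\{x\}}(X+x').
\]
These polynomials vanish at $0$, and evaluating the quotients $p_x/X$ at the points $-x'$ shows that they are linearly independent. So Theorem~\ref{ergodic} applies to them. Take $f_x=1_A$ for $x\in S$ and $f_x=1-1_A$ for $x\in T$.

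If $0<\mu(A)<1$, the limit in Theorem~\ref{ergodic} is positive. Since $\#\Psi_j\to\infty$, the function $\prod_x f_x\circ\tau_{p_x(c)}$ is then non-zero for infinitely many $c$. Choose such a $c$ with $-c\notin S\cup T$, and a point $V\in\CX$ where the function is non-zero. Then $p_x(c)\in V$ for $x\in S$, and $p_x(c)\notin V$ for $x\in T$. But $p_x(c)=\lambda/(x+c)$ with $\lambda=c\prod_{x'\in S\cup T}(c+x')$. So $V$ separates $(S,T)$, a contradiction.

Thus $\mu(E)=0$ for every ergodic $\mu$. By ergodic decomposition, the same holds for every invariant probability measure on $\CX$.

The rest is Furstenberg's correspondence argument. Fix a F\o lner sequence $(\Psi_j)$ in $k$, and suppose that the inequality fails for each $\Psi_j$, with data $V_j,z_j,w_j$. Then $w_j\neq0$, and $W_j=w_j^{-1}(V_j-z_j)$ lies in $\CX$. The average of the Dirac measures at the points $\tau_\psi W_j$, for $\psi\in\Psi_j$, gives $E$ mass greater than $\varepsilon$. A weak limit point of these averages is invariant and gives $E$ mass at least $\varepsilon$, which is impossible.
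\end{proof}

Next we introduce boxes. Let $t_1,\ldots,t_r$ be a transcendence basis of $k$, where $r=0$ is allowed, and put $t_0=2$. Choose a primitive element $\theta$ of $k/\bbq(t_1,\ldots,t_r)$ whose monic minimal polynomial has coefficients in $\bbz[t_1,\ldots,t_r]$, and let $d$ be its degree. The ring
\[
R=\bbz[t_1,\ldots,t_r,\theta]
\]
has fraction field $k$. The monomials $t_1^{\alpha_1}\cdots t_r^{\alpha_r}\theta^j$ with $0\leq j<d$ form a $\bbz$-basis of $R$. After scaling, we assume that $S\cup T\subset R$.

For $n=(n_0,\ldots,n_r)\in\bbn^{r+1}$, let $B(n)$ be the set of elements of $R$ that, in this basis, have degree at most $n_i$ in $t_i$ for $1\leq i\leq r$ and have all coefficients of absolute value at most $2^{n_0}$. It is the set of integer points of a cube of dimension
\[
D(n)=d\prod_{i=1}^r(n_i+1).
\]
We write $\bv_0,\ldots,\bv_r$ for the standard basis of $\bbz^{r+1}$ and $\one$ for its sum. Vectors are compared entry by entry.

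\begin{lem}\label{boxes}
Let $n\in\bbn^{r+1}$, let $0\leq i\leq r$, and let $e,s\in\bbn$.
\begin{enumerate}
\item We have $B(n)\pm B(n)\subset B(n+\one)$ and $t_i^eB(n)\subset B(n+e\bv_i)$. For each $f\in R$ there is a constant $C$, independent of $n$, with $fB(n)\subset B(n+C\one)$.
\item If $n_i\geq2e$, then each $f\in B(n)$ can be written as $t_i^eg+h$ with $g,h\in B(n-e\bv_i)$.
\item Suppose that $n\geq s\one$ and $f\in B(n-s\one)$. If $u$ is uniformly distributed on $B(n)$, then the laws of $u$ and $u+f$ differ by at most $2^{-s}D(n)$ in total variation.
\end{enumerate}
\end{lem}

\begin{proof}
The first two inclusions in (1) are clear. The third holds because multiplication by $f$ is given by a fixed $d\times d$ matrix over $\bbz[t_1,\ldots,t_r]$. For (2) with $i\geq1$, separate the monomials divisible by $t_i^e$ from the others. For (2) with $i=0$, divide each coefficient by $2^e$, rounding towards zero. In (3), each of the $D(n)$ coordinates of $u$ is uniform on $2^{n_0+1}+1$ consecutive integers and is shifted by at most $2^{n_0-s}$.
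\end{proof}

Now fix the constants
\[
\delta=\frac1{4m},\qquad \eta=\frac1{2\,\#T},\qquad \varepsilon=\frac{\delta\eta}{2}.
\]
Take $\Psi$ from Proposition~\ref{boundary} for this $\varepsilon$, and choose a non-zero $q\in R$ with $q\Psi\subset R$. For $y\in T$, put
\[
\Delta_y=\prod_{x\in S}(x-y)\neq0.
\]
Given $\lambda\in k^\times$ and $n\in\bbn^{r+1}$, we say that $V$ {\bf fills} $(\lambda,n)$ if there is $a\in k$ with
\[
\#\{u\in B(n)\mid a+\lambda u\notin V\}\leq\delta\,\#B(n).
\]

The next proposition is the heart of the paper. It enlarges a filled box by about $e$ in a chosen direction, at a cost of about $2\sqrt e$ in the others.

\begin{prop}\label{refine}
The following holds for every sufficiently large integer $e$, with $s=\lfloor\sqrt e\rfloor$. Let $V\in\CX$ fill $(\lambda,n)$, where
\[
(m+2)e\one\leq n\leq(m+4)e\one,
\]
and let $0\leq i\leq r$. Then there is $y\in T$ such that $V$ fills
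\[
\Bigl(\frac{q\Delta_y}{y+t_i^e}\,\lambda,\ n^*\Bigr)
\]
for every $n^*\in\bbn^{r+1}$ with $n^*\leq n+e\bv_i-2s\one$.
\end{prop}

\begin{proof}
Inside the argument of a box, $O(1)$ will stand for $C\one$, where $C\in\bbn$ depends only on the data fixed above. The symbol $o(1)$ refers to $e\to\infty$ and is uniform in all other choices. All boxes below have dimension $O(e^r)$, so the bound in Lemma~\ref{boxes}(3) is $o(1)$, even if $s$ is decreased by a constant.

Replacing $V$ by $\lambda^{-1}V$, we may assume that $\lambda=1$. Let $a$ be as in the definition of filling. Put
\[
c=t_i^e,\qquad P=\prod_{x\in S}(x+c),\qquad n'=n-me\bv_i-s\one.
\]
For large $e$ we have $-c\notin S\cup T$. Let $u$ and $\nu$ be independent and uniformly distributed on $B(n)$ and $B(n')$ respectively, and consider the random points
\[
z_x=a+u+\frac{P\nu}{x+c}\qquad(x\in S\cup T).
\]

\emph{Step 1: choice of $y$.} For $x\in S$, the element $P/(x+c)$ is a fixed polynomial of degree $m-1$ over $R$, evaluated at $c$. By Lemma~\ref{boxes}(1),
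\[
P\nu/(x+c)\in B(n-s\one+O(1)).
\]
Conditioning on $\nu$ and using Lemma~\ref{boxes}(3), we get $\Prob(z_x\notin V)\leq\delta+o(1)$. Since $m\delta=1/4$, all the $z_x$ with $x\in S$ lie in $V$ with probability at least $1/2$. Whenever this happens, some $z_y$ with $y\in T$ also lies in $V$, because $V$ does not separate $(S,T)$. So we can fix $y\in T$ such that $z=z_y$ satisfies
\begin{equation}\label{density}
\Prob(z\in V)\geq\eta.
\end{equation}

\emph{Step 2: the law of $z$ is almost invariant.} Let $w\in B(n+e\bv_i-2s\one)$, and put
\[
\widetilde w=\frac{q\Delta_y}{y+c}\,w.
\]
We claim that, for each $\psi\in\Psi$, the laws of $z$ and $z+\psi\widetilde w$ differ by $o(1)$ in total variation.

Starting from $f_0=q\psi w$, we construct elements
\[
f_l\in B\bigl(n+(1-l)e\bv_i-2s\one+O(1)\bigr)\qquad(0\leq l\leq m+1).
\]
For $l\leq m$, the $i$-th entry of this vector is at least $3e-2s\geq2e$. So Lemma~\ref{boxes}(2) gives
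\[
f_l=cg_l+h_l,\qquad g_l,h_l\in B(n-le\bv_i-2s\one+O(1)).
\]
Put $f_{l+1}=h_l-yg_l$. It lies in the required box, and $f_l=(y+c)g_l+f_{l+1}$. With $g=g_0+\cdots+g_m$ and $\nu_1=f_{m+1}$, we obtain $f_0=(y+c)g+\nu_1$, where
\[
g\in B(n-2s\one+O(1)),\qquad \nu_1\in B(n'-s\one+O(1)).
\]

Dividing $\prod_{x\in S}(x+X)$ by $y+X$ shows that $P=\Delta_y+(y+c)Q(c)$, for a fixed $Q\in R[X]$ of degree $m-1$. Therefore
\[
\psi\widetilde w=\frac{\Delta_yf_0}{y+c}=u_1+\frac{P\nu_1}{y+c},
\qquad\text{where } u_1=\Delta_yg-Q(c)\nu_1.
\]
By Lemma~\ref{boxes}(1), $u_1\in B(n-2s\one+O(1))$. Thus adding $\psi\widetilde w$ to $z$ amounts to replacing $(u,\nu)$ by $(u+u_1,\nu+\nu_1)$. The elements $u_1$ and $\nu_1$ are not random, so the claim follows from Lemma~\ref{boxes}(3).

\emph{Step 3: from positive density to filling.} Let $w$ be as in Step 2. For each $\psi\in\Psi$, the claim gives
\[
\Prob(z\in V,\ z+\widetilde w\notin V)\leq
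\Prob(z+\psi\widetilde w\in V,\ z+\psi\widetilde w+\widetilde w\notin V)+o(1).
\]
Average over $\psi$, and apply Proposition~\ref{boundary} to each value of $z$. For large $e$, this and \eqref{density} yield
\[
\Prob(z\in V,\ z+\widetilde w\notin V)\leq\varepsilon+o(1)\leq\delta\eta\leq\delta\,\Prob(z\in V).
\]
Now average over $w\in B(n^*)$. It follows that some value $z\in V$ satisfies $z+\widetilde w\notin V$ for at most $\delta\,\#B(n^*)$ elements $w\in B(n^*)$. This is the assertion.
\end{proof}

\section{Definability of the integers in characteristic $0$}

We now pass to an arbitrary field of characteristic $0$. Iterating Proposition~\ref{refine} gives the combinatorial theorem, and the answer to the Question follows from it.

\begin{thm}\label{pattern}
Let $K$ be a field of characteristic $0$, and let $S,T\subset K$ be disjoint finite sets. There is a finite set $\Phi\subset K$ with the following property. For every finite set $V$ with $\Phi\subset V\subset K$, there are $a,\lambda,c\in K$ such that $-c\notin S\cup T$ and
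\[
S=\Bigl\{x\in S\cup T\ \Big|\ a+\frac{\lambda}{x+c}\in V\Bigr\}.
\]
\end{thm}

\begin{proof}
After enlarging $S$ and $T$, we may assume that both are non-empty. Let $k=\bbq(S\cup T)$. We will find $\Phi$, $a$, $\lambda$ and $c$ inside $k$, so we may replace $V$ by $V\cap k$ and use the notation of Section~2.

Embed $k$ in $\bbc$ so that $|t_i|>1$ for all $i$. Choose $e$ so large that Proposition~\ref{refine} applies, that $2(r+1)s\leq e$, and that
\begin{equation}\label{contract}
\Bigl|\frac{q\Delta_y}{y+t_i^e}\Bigr|\leq\frac12\qquad(y\in T,\ 0\leq i\leq r).
\end{equation}
Put $N=(m+3)e$ and $\Phi=B(N\one)$. Suppose that a finite set $V\supset\Phi$ does not separate $(S,T)$. Then $V\in\CX$, and $V$ fills $(1,N\one)$.

Define $n^{(0)}=N\one$ and
\[
n^{(i+1)}=n^{(i)}+e\bv_i-2s\one\qquad(0\leq i\leq r).
\]
All these vectors lie between $(m+2)e\one$ and $(m+4)e\one$, and $n^{(r+1)}\geq N\one$. Suppose that $V$ fills $(\lambda,N\one)$. Apply Proposition~\ref{refine} for $i=0,\ldots,r$ in turn, taking $n^*=n^{(i+1)}$ when $i<r$ and $n^*=N\one$ when $i=r$. By \eqref{contract}, $V$ fills $(\lambda',N\one)$ for some $\lambda'$ with $0<|\lambda'|\leq|\lambda|/2$. Hence $V$ fills $(\lambda,N\one)$ for infinitely many $\lambda$.

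For each such $\lambda$, at least two points of some set $a+\lambda\Phi$ lie in $V$, because $\delta\leq1/4$ and $\#\Phi\geq3$. So $\lambda=(v-v')/(u-u')$ with $v,v'\in V$ and distinct $u,u'\in\Phi$. There are only finitely many such quotients, a contradiction.
\end{proof}

Theorem~\ref{pattern} fails for $\overline{\bbf}_p$. Take $\#S\geq3$ and $T\neq\emptyset$, and let $V$ be a finite subfield containing $S\cup T$. A M\"obius transformation sending $S$ into $V$ is defined over $V$, so it sends $T$ into $V\cup\{\infty\}$.

Let $\CK$ be an expansion of a field $K$. A family $(V_b)_{b\in I}$ of subsets of $K$ is \emph{definable} if $I\subset K^l$ and $\{(x,b)\mid b\in I,\ x\in V_b\}$ are definable in $\CK$ with parameters.

\begin{thm}\label{main}
Let $\CK$ be an expansion of a field $K$ of characteristic $0$. Suppose that some definable family of finite subsets of $K$ is cofinal. Then
\begin{enumerate}
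\item the finite subsets of $K$ are exactly the members of one definable family,
\item $\bbz$ is definable in $\CK$, and
\item the first-order theory of $\CK$, without parameters, is undecidable.
\end{enumerate}
\end{thm}

\begin{proof}
Let $(V_b)_{b\in I}$ be the given family. The sets
\begin{equation}\label{family}
\Bigl\{x\in V_b\ \Big|\ x+c\neq0,\ a+\frac{\lambda}{x+c}\in V_{b'}\Bigr\},
\end{equation}
for $b,b'\in I$ and $a,\lambda,c\in K$, form a definable family of finite sets. Let $S\subset K$ be finite. Choose $b$ with $S\subset V_b$, and put $T=V_b\setminus S$. Take $\Phi$ from Theorem~\ref{pattern}, and choose $b'$ with $\Phi\subset V_{b'}$. That theorem supplies $a,\lambda,c$ for which the set \eqref{family} is $S$. This proves (1).

An element $x\in K$ lies in $\bbn$ if and only if there is a finite set $S\ni0$ such that each $y\in S$ satisfies $y=x$ or $y+1\in S$. Indeed, for $x\in\bbn$ one can take $S=\{0,\ldots,x\}$, while for $x\notin\bbn$ such a set would contain all of $\bbn$. By (1) this condition is first-order, which proves (2).

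Let $\varphi(x,p_0)$ define $\bbn$, where $p_0$ is a tuple of parameters. Consider the tuples $p$ for which $\varphi(K,p)$, with the operations of $K$, is a model of Robinson's arithmetic. They form a non-empty set that is definable without parameters, since this theory has finitely many axioms. The sentences true in all these models form a consistent extension of Robinson's arithmetic, and it would be decidable if the theory of $\CK$ were. No such extension is decidable \cite{TMR}, so (3) follows.
\end{proof}

\begin{cor}
Let $K$ be a field of characteristic $0$, and let $\preceq$ be a total preorder on $K$ in which every element has finitely many predecessors. Then $(K,+,\cdot,\preceq)$ defines $\bbz$ and has undecidable theory.
\end{cor}

\begin{proof}
The sets $\{x\mid x\preceq b\}$ form a cofinal definable family of finite sets.
\end{proof}

This applies to every enumeration of $\overline{\bbq}$ or of the real algebraic numbers. It also applies to comparison of Weil heights on any subfield of $\overline{\bbq}$ with the Northcott property.

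\section{Projections of curves and algebraic closedness}

This section treats pure fields. We say that $K$ is {\bf minimal on curves} if, for every algebraic set $C\subset\bba^n$ over $K$ of dimension at most $1$ and every $f\in K[x_1,\ldots,x_n]$, the set $f(C(K))$ is finite or cofinite in $K$. This condition concerns only rational points on curves. It places no direct restriction on other definable sets.

\begin{thm}\label{main2}
Let $K$ be a field of characteristic $0$ that is minimal on curves. Then either $K$ is algebraically closed, or the three conclusions of Theorem~\ref{main} hold in the field $K$.
\end{thm}

The proof ends with the familiar argument that a generic polynomial cannot both be irreducible and have a root. For minimal fields, algebraic closedness is known to follow once the generic type is symmetric (see \cite{KTW}). Here the absence of a cofinal family takes the place of that symmetry.

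Write $\forall^*$ for ``for all but finitely many elements of $K$''. Call a set $Z\subset K^n$ \emph{full} if
\[
\forall^*a_1\ \forall^*a_2\cdots\forall^*a_n\quad(a_1,\ldots,a_n)\in Z.
\]
The order of the coordinates matters. The full sets form a proper filter, and by induction on $n$ this filter contains the complement of every hypersurface.

\begin{lem}\label{exchange}
Let $K$ be a field of characteristic $0$ that is minimal on curves and has no cofinal definable family of finite sets. Let $n\geq2$ and $1\leq j\leq n$. Suppose that each of
\[
u=(u_1,\ldots,u_n),\qquad u'=(u_1,\ldots,u_{j-1},u_{j+1},\ldots,u_n,v)
\]
is an algebraically independent tuple in $K[x_1,\ldots,x_n]$. If $u(K^n)$ is full, then so is $u'(K^n)$.
\end{lem}

\begin{proof}
Let $\pi\colon\bba^n\to\bba^{n-1}$ be the dominant map with coordinates $u_i$ for $i\neq j$. For $a=(a_i)_{i\neq j}\in K^{n-1}$, put
\[
C_a=\pi^{-1}(a),\qquad V_a=u_j(C_a(K)),\qquad V'_a=v(C_a(K)).
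\]
Take an irreducible polynomial $G(A,Y,Z)$ over $K$ with $G(\pi,u_j,v)=0$, where $A$ is a tuple of $n-1$ variables. It has positive degree in $Y$, because $u'$ is algebraically independent. So its coefficients with respect to $Y$ have no common factor. By Gauss's lemma they generate the unit ideal of $K(A)[Z]$, and hence the ideal they generate in $K[A,Z]$ contains a non-zero $h\in K[A]$.

Choose a hypersurface $\Sigma\subset\bba^{n-1}$ over $K$ that contains the zeros of $h$ and all $a$ with $\dim C_a>1$. Let $a\notin\Sigma$. Then $V_a$ and $V'_a$ are each finite or cofinite. Moreover $G(a,Y,z)$ is a non-zero polynomial in $Y$ for every $z\in K$. So if $V_a$ is infinite, then $V'_a$ is infinite, and therefore cofinite.

For $a\notin\Sigma$, the set $V_a$ is cofinite exactly when $V_a\cup(V_a+c)=K$ for some $c\in K$. So the translates of the finite sets $V_a$ with $a\notin\Sigma$ form a definable family. It is not cofinal, and we fix a finite set $\Phi$ contained in none of its members. We have shown:
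\begin{equation}\label{test}
\text{if $a\notin\Sigma$ and $V_a$ contains a translate of $\Phi$, then $V'_a$ is cofinite.}
\end{equation}

The fullness of $u(K^n)$ says that
\[
\forall^*a_1\cdots\forall^*a_{j-1}\ \forall^*x\ \forall^*a_{j+1}\cdots\forall^*a_n\quad x\in V_a.
\]
Every cofinite set contains a translate of $\Phi$, and $\forall^*$ commutes with finite conjunctions. So the set of $a$ for which $V_a$ contains a translate of $\Phi$ is full in $K^{n-1}$. It remains full after removing $\Sigma$. By \eqref{test}, $u'(K^n)$ is full.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Theorem~\ref{main}, we may assume that $K$ has no cofinal definable family of finite sets. Suppose that $L/K$ is an extension of finite degree $n\geq2$, with basis $\omega_1,\ldots,\omega_n$. Write the characteristic polynomial of $\sum x_i\omega_i$ as
\[
X^n+y_1X^{n-1}+\cdots+y_n,\qquad y_i\in K[x_1,\ldots,x_n].
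\]
Over $\overline K$, the $y_i$ are up to sign the elementary symmetric functions of $n$ independent linear forms. So $y=(y_1,\ldots,y_n)$ is algebraically independent.

The tuple $(x_1,\ldots,x_n)$ has full image. We remove the $x_i$ one at a time, each time appending some $y_l$ that keeps the tuple algebraically independent. Such a $y_l$ exists because $K(y)$ has transcendence degree $n$ over $K$. By Lemma~\ref{exchange} the image remains full, and we arrive at a permutation of $y$. The same lemma with $v=u_j$ moves any entry to the last place, so $y(K^n)$ itself is full.

An element of $L$ whose characteristic polynomial has non-zero discriminant generates $L$. It follows that the set of $a\in K^n$ for which $X^n+a_1X^{n-1}+\cdots+a_n$ is irreducible over $K$ is full.

On the other hand, for any $a_1,\ldots,a_{n-1}$, the polynomial $X^n+a_1X^{n-1}+\cdots+a_{n-1}X$ takes infinitely many values on $K$, and hence cofinitely many. So the set of $a$ for which $X^n+a_1X^{n-1}+\cdots+a_n$ has a root in $K$ is also full. These two full sets are disjoint, which is impossible.
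\end{proof}

\begin{cor}
Let $K$ be a field of characteristic $0$ that is minimal on curves. Then $K$ is algebraically closed in each of the following cases:
\begin{enumerate}
\item the theory of $K$ is decidable,
\item the theory of $K$ lacks the independence property or lacks the strict order property (for instance, it is NIP or simple),
\item $K$ is minimal.
\end{enumerate}
In case (3) the hypothesis on curves holds automatically.
\end{cor}

\begin{proof}
Otherwise the conclusions of Theorem~\ref{main} hold in $K$. Then the theory of $K$ is undecidable, the family of all finite sets witnesses both the independence property and the strict order property, and $\bbz$ is a definable set that is neither finite nor cofinite.
\end{proof}

\end{document}
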